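\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\subset}{\subseteq}
\renewcommand{\hat}{\widehat}
\renewcommand{\bar}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\E{\mathcal{E}}
\def\HH{\mathcal{H}}
\def\hh{\mathfrak{h}}
\def\one{\mathbf{1}}
\def\nn{\mathbf{n}}

\title[Sharp bounds for minimal extrapolation]{Sharp support bounds for Beurling minimal extrapolation}
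\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda\subset\Z^d$ be a set of $N$ frequencies and let $F$ be a non-zero function on $\Lambda$. A \emph{minimal extrapolation} of $F$ is a complex measure on $\T^d$ of least total variation whose Fourier transform equals $F$ on $\Lambda$. Benedetto and Li proved that the minimal extrapolations are supported in a null set unless a certain set $\Gamma\subset\Lambda$ has exactly one element. We prove a quantitative theorem that covers all data. The union $S$ of the supports is either all of $\T^d$, a case we characterize, or has $(d-1)$-dimensional measure at most the first intrinsic volume of the convex hull of $\Lambda$. For $\Lambda=\{-M,\dots,M\}^2$ the length of $S$ is thus at most $4M$, and this value is attained. If $\Lambda$ affinely spans $\R^d$, then some minimal extrapolation has at most $2N-d-1$ atoms. For every $d$ and every $N\geq 2d+5$, there are $\Lambda$ and $F$ whose only minimal extrapolation has exactly this many atoms. Finally, for every cube of frequencies in every dimension $d\geq 2$, there is an open set of data with $\Gamma=\emptyset$ that have singular continuous minimal extrapolations. Hence the discreteness which holds for $d=1$ does not extend to higher dimensions, even for generic data.
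\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A diffraction limited instrument records finitely many Fourier coefficients of an object. A standard way to supply the missing ones is to choose a measure of least total variation that fits the record. An object can be recovered in this way only if it is itself such a minimizer, so the structure of the minimizers limits what the method can do. Two kinds of objects lead to two questions.
\begin{enumerate}[(a)]
\item
Point sources are modeled by discrete measures. How many sources can be recovered from $N$ Fourier coefficients?
\item
Filaments and interfaces are modeled by measures on curves and hypersurfaces. How large can the support of a singular minimizer be, and do such minimizers disappear when the data is perturbed?
\end{enumerate}

\subsection{Problem statement}

Let $M(\T^d)$ denote the complex Radon measures on $\T^d=(\R/\Z)^d$, with the total variation norm $\|\cdot\|$. We write $e_m(x)=e^{2\pi im\cdot x}$ and $\hat\nu(m)=\int\bar{e_m}\,d\nu$. Given a finite set $\Lambda\subset\Z^d$ and non-zero \emph{data} $F\in\C^\Lambda$, the super-resolution problem is
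\begin{equation}
\label{SR}\tag{SR}
\argmin_{\nu\in M(\T^d)}\|\nu\|\quad\text{subject to}\quad\hat\nu=F\quad\text{on }\Lambda.
\end{equation}
Its solutions are the \emph{minimal extrapolations} of $F$. Let $\E$ be the set of solutions, let $\epsilon>0$ be their common norm, and put
\[
\Gamma=\{m\in\Lambda\colon|F(m)|=\epsilon\},
\qquad
S=\bigcup_{\nu\in\E}\supp(\nu).
\]
The most important frequency sets are the cubes $\Lambda_M=\{-M,\dots,M\}^d$, where $M\geq1$.

\subsection{Background}

Minimal extrapolation goes back to Beurling \cite{Beu}. It entered super-resolution through the work of de Castro and Gamboa \cite{dCG} and of Cand\`es and Fernandez-Granda \cite{CFG}, who gave conditions under which a discrete measure is the only solution of \eqref{SR}. For arbitrary data and frequencies there is the following result.

\begin{theorem}[Benedetto and Li, Theorem 1.4, \cite{BL}]
\label{thm BL}
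\leavevmode
\begin{enumerate}[(a)]
\item
If $\Gamma=\emptyset$, then $S$ lies in a closed set of Lebesgue measure zero, which is finite if $d=1$.
\item
If $\#\Gamma\geq2$, then $S$ lies in the intersection of the periodic hyperplanes $\{F(m)e_m=F(n)e_n\}$, taken over distinct $m,n\in\Gamma$.
\end{enumerate}
\end{theorem}

The theorem omits the case $\#\Gamma=1$, and part (a) gives no bound on the size of $S$. For real measures, $d=1$, and $\Lambda=\Lambda_M$, both gaps have since been closed. Debarre, Denoyelle, and Fageot \cite{DDF} showed that the solution is then unique, with at most $2M$ atoms, unless the Toeplitz matrix of the data is definite, in which case there are infinitely many solutions; see also Condat \cite{Con}.

In any dimension, representer theorems give a solution with at most as many atoms as there are real constraints \cite{FJ,FW,BC}. Here this number is $2N$, where $N=\#\Lambda$, and the classical representation theorem for complex linear functionals lowers it to $2N-1$ \cite{RS,Sin}. For positive measures with prescribed moments, the union of the supports is the \emph{core variety} studied by Blekherman and Fialkow \cite{BF} and by di Dio and Schm\"udgen \cite{dDS}. The number of atoms needed in the worst case is called the Carath\'eodory number. Di Dio and Kummer \cite{dDK} obtained strong bounds for it in polynomial moment problems, but its exact value is seldom known.

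\subsection{Our approach}

Let $P(\Lambda)$ be the complex span of $\{e_m\colon m\in\Lambda\}$. For $f\in P(\Lambda)$, put $\<f,F\>=\sum_{m\in\Lambda}\hat f(m)\bar{F(m)}$, and for $n\in\Gamma$, put $\varphi_n=\epsilon^{-1}F(n)e_n$. The \emph{width} of $\Lambda$ in the direction $\theta\in\R^d$ and the \emph{first intrinsic volume} of its convex hull are
\[
w_\Lambda(\theta)=\max_{m,n\in\Lambda}\theta\cdot(m-n),
\qquad
V_1(\Lambda)=\sqrt{\pi/2}\ \mathbb{E}\,w_\Lambda(\theta),
\]
where the expectation is over a standard Gaussian vector $\theta$. For example, $V_1(\Lambda_M)=2dM$. We write $\HH^{d-1}$ for $(d-1)$-dimensional Hausdorff measure and $\nn$ for a unit normal. The zero set of a non-zero trigonometric polynomial has a normal $\HH^{d-1}$-almost everywhere, see Section \ref{section zero}. The following is our main theorem.

\begin{theorem}
\label{thm main}
Let $\Lambda\subset\Z^d$ have $N$ elements and affine dimension $r$, and let $F\in\C^\Lambda$ be non-zero.
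\begin{enumerate}[(a)]
\item
The set $S$ is the zero set of a trigonometric polynomial, and the following are equivalent:
\begin{enumerate}[(i)]
\item $S=\T^d$;
\item some minimal extrapolation is not singular;
\item some minimal extrapolation has a zero-free trigonometric polynomial as its density;
\item $\Gamma=\{n\}$ for some $n$, and $\re\<f,F\>>0$ for every $f\in P(\Lambda)$ such that $\re(f\bar{\varphi_n})$ is non-negative and not identically zero.
\end{enumerate}
\item
If these conditions fail, in particular if $\#\Gamma\neq1$, then
\begin{equation}
\label{width}
\forall\theta\in\R^d,\quad\int_S|\theta\cdot\nn|\ d\HH^{d-1}\leq w_\Lambda(\theta),
\end{equation}
and consequently $\HH^{d-1}(S)\leq V_1(\Lambda)$.
\item
In all cases, some minimal extrapolation is a sum of at most $2N-r-1$ point masses.
\end{enumerate}
\end{theorem}

The bounds in (b) and (c) are sharp in the following senses.

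\begin{theorem}
\label{thm sharp}
\leavevmode
\begin{enumerate}[(a)]
\item
Let $d\geq1$ and $N\geq2d+5$. There exist $\Lambda\subset\Z^d$, with $N$ elements and affine dimension $d$, and data whose only minimal extrapolation has exactly $2N-d-1$ atoms.
\item
Let $d\geq2$. There is data on $\Lambda_M$ whose only minimal extrapolation has $2(2M)^d$ atoms. This is $(2-o(1))\,\#\Lambda_M$ as $M\to\infty$.
\item
For every $\Lambda$ with $N\geq2$ and every $\theta$, some data gives equality in \eqref{width}.
\item
If $d=2$, there is data on $\Lambda_M$ with $\Gamma=\emptyset$ and $\HH^1(S)=V_1(\Lambda_M)=4M$. If $d\geq3$, there is data on $\Lambda_M$ with $\Gamma=\emptyset$ and $\HH^{d-1}(S)\geq(d+1)M>V_1(\Lambda_M)/2$.
\end{enumerate}
\end{theorem}

One might hope that such large supports are exceptional, so that $S$ is finite for almost all data with $\Gamma=\emptyset$. This is false for every cube in every dimension $d\geq2$.

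\begin{theorem}
\label{thm open}
Let $d\geq2$ and $M\geq1$. There is a non-empty open set of data in $\C^{\Lambda_M}$ on which $\Gamma=\emptyset$ and $M\leq\HH^{d-1}(S)\leq2dM$. Each $F$ in this set has a singular continuous minimal extrapolation, with a continuous zero-free density with respect to $\HH^{d-1}|_S$, as well as discrete minimal extrapolations.
\end{theorem}

We comment on what these theorems add to earlier work.

\begin{enumerate}[(a)]
\item
\emph{The case $\#\Gamma=1$.} Theorem \ref{thm main}a,b places this case in a dichotomy: either there is a real-analytic minimal extrapolation, or all minimal extrapolations lie on one set of finite $(d-1)$-dimensional measure. When $d=1$ and $\Lambda=\Lambda_M$, the second alternative gives $\#S\leq2M$, and hence uniqueness by a Vandermonde determinant. So (iv) is then equivalent to non-uniqueness, which extends the criterion of \cite{DDF} to complex data.

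\item
\emph{The number of recoverable sources.} Theorems \ref{thm main}c and \ref{thm sharp}a show that, for $N\geq2d+5$, the largest number of atoms that \eqref{SR} can recover from $N$ affinely spanning frequencies is exactly $2N-d-1$. For cubes, the corresponding number is $N-1$ when $d=1$, and is asymptotic to $2N$ as soon as $d\geq2$. The rank test for uniqueness in \cite[Section 2.5]{BL} applies to at most $N$ atoms.

\item
\emph{Stability of singular continuous solutions.} The singular continuous minimal extrapolations exhibited in \cite{BL} are positive, and so have $\Gamma\neq\emptyset$. Theorem \ref{thm open} shows that they also occur under Theorem \ref{thm BL}a, and that no small perturbation of the data removes them or restores uniqueness.

\item
\emph{Mathematical connections.} Theorem \ref{thm main}a adapts known facts about truncated moment problems \cite{LM,BF,dDS}, and Theorem \ref{thm main}b uses the Crofton-type zero count familiar from nodal sets. The main new arguments are those for Theorems \ref{thm main}c, \ref{thm sharp}a, and \ref{thm open}. The last of these uses products of rotations of the kind that appear in quantum signal processing \cite{Haa,RC}.

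\item
\emph{What remains open.} For cubes, we determine the largest value of $\HH^{d-1}(S)$ only up to a factor of $2$ when $d\geq3$, and the largest number of recoverable atoms only asymptotically when $d\geq2$.
\end{enumerate}

\subsection{Outline}

Section \ref{section prelim} recalls duality for \eqref{SR}, and Section \ref{section S} describes $S$ exactly. Sections \ref{section zero} and \ref{section cara} bound the size of zero sets and the number of atoms. Theorem \ref{thm main} is proved in Section \ref{section proof}. Section \ref{section discrete} proves Theorem \ref{thm sharp}a,b, and Section \ref{section singular} proves Theorems \ref{thm sharp}c,d and \ref{thm open}.

\section{Mathematical Theory}

\subsection{Preliminary results}
\label{section prelim}

For $\varphi\in P(\Lambda)$ with $\|\varphi\|_\infty\leq1$, define
\[
X=\{x\in\T^d\colon|\varphi(x)|=1\},
\qquad
v(x)=\varphi(x)\big(\bar{e_m(x)}\big)_{m\in\Lambda}\in\C^\Lambda.
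\]
The data of a measure $\varphi\sigma$ is $\int v\,d\sigma$. We regard $\C^\Lambda$ as a \emph{real} vector space, so spans and linear independence in it are taken over $\R$. Its linear functionals are the maps $\re\<f,\cdot\>$ with $f\in P(\Lambda)$, and
\begin{equation}
\label{pairing}
\re\<f,v(x)\>=\re\big(f(x)\bar{\varphi(x)}\big).
\end{equation}
We call $\varphi$ a \emph{certificate} for $F$ if $\<\varphi,F\>=\epsilon$.

\begin{proposition}
\label{prop dual}
\leavevmode
\begin{enumerate}[(a)]
\item
The set $\E$ is non-empty and convex, and a certificate exists.
\item
If $n\in\Gamma$, then $\varphi_n$ is a certificate. If some certificate has $|\varphi|\equiv1$, then $\Gamma\neq\emptyset$.
\item
If $\varphi$ is a certificate, then each $\nu\in\E$ has the form $\varphi\sigma$, with $\sigma$ a positive measure on $X$.
\item
Let $\varphi\in P(\Lambda)$ satisfy $\|\varphi\|_\infty\leq1$, let $\sigma\neq0$ be a positive measure on $X$, and let $F=\int v\,d\sigma$. Then $\varphi$ is a certificate for $F$, $\epsilon=\|\sigma\|$, and $\varphi\sigma\in\E$.
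\end{enumerate}
\end{proposition}

\begin{proof}
Parts (a)--(c) are contained in \cite[Propositions 2.1 and 2.2]{BL}. For (d), we have $|\<\varphi,F\>|\leq\|\nu\|$ for each $\nu$ with data $F$, and so $\|\sigma\|=\<\varphi,F\>\leq\epsilon\leq\|\varphi\sigma\|=\|\sigma\|$.
\end{proof}

In particular, if $X$ is finite and the vectors $v(x)$, $x\in X$, are linearly independent, then $\sum_{x\in X}\varphi(x)\delta_x$ is the only minimal extrapolation of its data.

\subsection{A characterization of $S$}
\label{section S}

A certificate gives $S\subset X$, and the inclusion can be strict. The next proposition is a version, for complex measures, of the description of the core variety by faces of the moment cone \cite{BF,dDS}.

\begin{proposition}
\label{prop S}
Let $\varphi$ be a certificate for $F$, and let $L$ be the span of $v(S)$.
\begin{enumerate}[(a)]
\item
$S=\{x\in X\colon v(x)\in L\}$, and this is the zero set of a trigonometric polynomial.
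\item
There is $\nu_0\in\E$ such that $v(\supp\nu_0)$ spans $L$. For any such $\nu_0$, and any finite positive measure $\tau$ with $\supp\nu_0\subset\supp\tau\subset S$, there is a strictly positive trigonometric polynomial $h$ with $h\varphi\tau\in\E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Finitely many vectors in $v(S)$ span $L$, so an average of finitely many minimal extrapolations serves as $\nu_0=\varphi\sigma_0$. Put $S'=\{x\in X\colon v(x)\in L\}$, which contains $S$. We first prove (b) with $S'$ in place of $S$.

The map $g\mapsto\int gv\,d\sigma_0$ from real continuous functions to $L$ is onto. Indeed, a functional that annihilates its range vanishes at $v(x)$ for $\sigma_0$-a.e.\ $x$, hence for all $x\in\supp\sigma_0$. Therefore the vectors $\int(1+g)v\,d\sigma_0$, with $\|g\|_\infty<1$, form a neighborhood of $F$ in $L$. Let $C\subset L$ be the convex cone of vectors $\int hv\,d\tau$, where $h$ is a strictly positive trigonometric polynomial. Approximating bump functions, we see that the closure of $C$ contains $v(x)$ for each $x\in\supp\tau$. It therefore contains the above neighborhood. A convex subset of $L$ has the same interior as its closure, so $F\in C$. Proposition \ref{prop dual}d now gives $h\varphi\tau\in\E$.

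For $x\in S'$, take $\tau=\sigma_0+\delta_x$ to conclude that $x\in S$. Thus $S=S'$. This is the zero set of $1-|\varphi|^2+\sum_j\ell_j(v)^2$, where $\{\ell_j\}$ is a basis of the functionals vanishing on $L$.
\end{proof}

\subsection{Zero sets of non-negative polynomials}
\label{section zero}

Let $Z$ be the zero set of a non-zero trigonometric polynomial. Then $Z$ is a null set, and it is algebraic in the standard embedding $\T^d\subset\R^{2d}$. It is therefore a finite disjoint union of analytic submanifolds of dimension at most $d-1$, see \cite[Section 2.9]{BCR}. Let $Z_0$ be the union of those of dimension $d-1$. The normal $\nn$ is defined up to sign on $Z_0$, and $\HH^{d-1}(Z\setminus Z_0)=0$.

\begin{proposition}
\label{prop zero}
Let $\Phi\geq0$ be a non-zero element of $P(\Lambda-\Lambda)$, with zero set $Z$. Then $\int_Z|\theta\cdot\nn|\,d\HH^{d-1}\leq w_\Lambda(\theta)$ for all $\theta\in\R^d$, and $\HH^{d-1}(Z)\leq V_1(\Lambda)$.
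\end{proposition}

\begin{proof}
Let $\theta\in\Z^d$. If $x\notin Z$, then $t\mapsto\Phi(x+t\theta)$ is a non-zero trigonometric polynomial of degree at most $w_\Lambda(\theta)$. Its zeros have even order, so at most $w_\Lambda(\theta)$ of them lie in $[0,1)$. The map $(y,t)\mapsto y-t\theta$ from $Z_0\times[0,1)$ to $\T^d$ has Jacobian $|\theta\cdot\nn(y)|$. By the area formula,
\[
\int_{Z_0}|\theta\cdot\nn|\ d\HH^{d-1}
=\int_{\T^d}\#\{t\in[0,1)\colon x+t\theta\in Z_0\}\ dx
\leq w_\Lambda(\theta).
\]
Taking the coordinate vectors for $\theta$ shows that $\HH^{d-1}(Z)<\infty$. Both sides of the inequality are therefore continuous and homogeneous in $\theta$, and it extends to $\R^d$. Finally, average over a standard Gaussian $\theta$ and use $\mathbb{E}|\theta\cdot\nn|=\sqrt{2/\pi}$.
\end{proof}

\subsection{A Carath\'eodory theorem for torus actions}
\label{section cara}

A standard way to count atoms is to subtract a point mass until the boundary of the moment cone is reached, see \cite{dDK,LSS}. We show that, when this is done repeatedly, each dimension of translation symmetry saves one atom.

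Let $\mathcal V$ be a finite-dimensional, translation invariant space of real trigonometric polynomials on a torus $G$, with $1\in\mathcal V$. An \emph{invariant pair} $(Y,H)$ consists of a non-empty closed set $Y\subset G$ and a closed connected subgroup $H$ with $Y+H=Y$. The Lie algebra of $H$ acts by differentiation on the space of restrictions $W=\mathcal V|_Y$. Let $\hh$ be the resulting space of operators on $W$, and put
\[
\beta(Y,H)=\dim W-\dim\hh.
\]
Fix an $H$-invariant inner product on $W$. The operators in $\hh$ commute and are skew. A linear space of commuting skew operators on $\R^k$ has dimension at most $k/2$, because they are simultaneously block diagonal with blocks of size at most $2$. In particular, $\beta(Y,H)\geq1$.

\begin{proposition}
\label{prop cara}
Let $(Y,H)$ be an invariant pair.
\begin{enumerate}[(a)]
\item
Let $p\in W$ be non-negative and non-zero, with non-empty zero set $Y'\subset Y$. Let $H'$ be the identity component of the stabilizer of $p$ in $H$. Then $(Y',H')$ is an invariant pair, and $\beta(Y',H')\leq\beta(Y,H)-1$.
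\item
For each finite positive measure on $Y$, there is a sum of at most $\beta(Y,H)$ positive point masses in $Y$ that gives the same integral to every function in $\mathcal V$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Clearly $Y'+H'=Y'$. Let $\mathcal K\subset W$ consist of the functions vanishing on $Y'$, and put
\[
\hh_1=\{D\in\hh\colon Dp=0\},
\qquad
\hh_2=\{D\in\hh_1\colon DW\subset\mathcal K\}.
\]
The Lie algebra of $H'$ acts on $W$ through $\hh_1$, and on $\mathcal V|_{Y'}=W/\mathcal K$ through $\hh_1/\hh_2$. Hence
\[
\beta(Y',H')=\dim W-\dim\mathcal K-\dim\hh_1+\dim\hh_2.
\]
The space $\mathcal K$ contains the following three subspaces.
\begin{itemize}
\item
The line $\R p$.
\item
The space $\hh p$, of dimension $\dim\hh-\dim\hh_1$. It lies in $\mathcal K$ because each $y\in Y'$ minimizes $p$ on $y+H$.
\item
The span $W_2$ of the ranges of the operators in $\hh_2$. These operators preserve $W_2$ and vanish on its orthogonal complement, so they act faithfully on $W_2$. Thus $\dim W_2\geq\dim\hh_2$.
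\end{itemize}
The three subspaces are mutually orthogonal. Indeed, $p\perp Dp$ for $D\in\hh$ by skewness, and each operator in $\hh_2$ kills both $p$ and $Dp$, so that its range is orthogonal to them. Therefore $\dim\mathcal K\geq1+\dim\hh-\dim\hh_1+\dim\hh_2$, which proves (a).

(b) We use induction on $\dim W$. The functionals on $W$ given by positive measures on $Y$ form a convex cone $C$, which is closed because $Y$ is compact and $1\in W$. Let $\ell\in C$, pick $y\in Y$, and let $t\in[0,\ell(1)]$ be the largest number for which $\ell'=\ell-t\delta_y$ lies in $C$. If $\ell'=0$, then one atom suffices. Otherwise, since $\ell'$ is a boundary point of $C$, there is a non-zero $p\in W$ with $p\geq0$ and $\ell'(p)=0$. A measure representing $\ell'$ is supported in the zero set $Y'$ of $p$, and $\dim\mathcal V|_{Y'}<\dim W$. By the induction hypothesis and (a), $\ell'$ is represented by at most $\beta(Y,H)-1$ atoms. Adding $t\delta_y$ completes the proof.
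\end{proof}

\subsection{A quantitative analogue of Beurling's theorem}
\label{section proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
(a) The first assertion is Proposition \ref{prop S}a. It shows that $S$ is either null or all of $\T^d$, so (ii) implies (i). Proposition \ref{prop S}b, with $\tau$ equal to Lebesgue measure, shows that (i) implies (iii), and (iii) plainly implies (ii).

Assume (iii). Theorem \ref{thm BL} gives $\Gamma=\{n\}$. By Proposition \ref{prop dual}b,c, the density in (iii) is $h\varphi_n$ with $h>0$. Then $\re\<f,F\>=\int\re(f\bar{\varphi_n})\,h\,dx$, and (iv) follows.

Assume (iv), and use the certificate $\varphi_n$, for which $X=\T^d$. Let $C$ be the cone of vectors $\int v\,d\sigma$ with $\sigma\geq0$. By \eqref{pairing}, condition (iv) says that every functional which is non-negative and not identically zero on $C$ is positive at $F$. Hence $F$ lies in the relative interior of $C$. For each $x\in\T^d$, we then have $F-tv(x)\in C$ for some $t>0$, so some minimal extrapolation has an atom at $x$. This proves (i).

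(b) By Proposition \ref{prop zero}, it suffices to find a non-zero $\Phi\geq0$ in $P(\Lambda-\Lambda)$ that vanishes on $S$. We use Proposition \ref{prop dual}b,c. If $\Gamma=\emptyset$, take $\Phi=1-|\varphi|^2$ for any certificate $\varphi$. If $\Gamma$ contains distinct points $m$ and $n$, take $\Phi=|\varphi_m-\varphi_n|^2$. If $\Gamma=\{n\}$ and (iv) fails, there is $f\in P(\Lambda)$ such that $\Phi=\re(f\bar{\varphi_n})$ is non-negative and non-zero, while $\re\<f,F\>\leq0$. For each $\varphi_n\sigma\in\E$ we have $\int\Phi\,d\sigma=\re\<f,F\>\leq0$, so $\Phi$ vanishes on $\supp\sigma$.

(c) Let $G=\T\times\T^d$, and let $\mathcal V$ be spanned by the constants and the functions $(t,x)\mapsto\re(e^{-2\pi it}f(x))$, where $f\in P(\Lambda)$. The non-zero frequencies of $\mathcal V$ are the $2N$ vectors $\pm(-1,m)$, $m\in\Lambda$, and they span a space of dimension $r+1$. Hence $\beta(G,G)=(2N+1)-(r+1)$.

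Let $\varphi$ be a certificate. The function $p(t,x)=1-\re(e^{-2\pi it}\varphi(x))$ is non-negative and non-zero, and its zero set is
\[
Y=\{(t,x)\colon\varphi(x)=e^{2\pi it}\}.
\]
By Proposition \ref{prop cara}a, there is an invariant pair $(Y,H)$ with $\beta(Y,H)\leq2N-r-1$. Projection identifies $Y$ with $X$, and it identifies $\re(e^{-2\pi it}f)$ with $\re(f\bar\varphi)$. Let $\varphi\sigma\in\E$. By Proposition \ref{prop cara}b and \eqref{pairing}, there is a positive measure $\sigma'$ on $X$, supported in at most $2N-r-1$ points, with $\int v\,d\sigma'=\int v\,d\sigma=F$. Then $\varphi\sigma'\in\E$.
\end{proof}

\section{Examples}

\subsection{Discrete measures}
\label{section discrete}

We begin with cubes. The idea is to place the real and imaginary parts of a measure on two different grids.

\begin{example}
Let $d\geq2$, and define $\varphi\in P(\Lambda_M)$ by
\[
\varphi(x)=\prod_{j=1}^d\cos(2\pi Mx_j)+i\prod_{j=1}^d\sin(2\pi Mx_j).
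\]
Expanding $\prod_j(\cos^2+\sin^2)(2\pi Mx_j)=1$ shows that $|\varphi|\leq1$, with equality exactly when all the mixed terms vanish. Since $d\geq2$, this means that all the sines vanish or all the cosines vanish. Thus $X=X_1\cup X_2$, where $X_1=(\frac1{2M}\Z/\Z)^d$ and $X_2=X_1+\frac1{4M}(1,\dots,1)$. We have $\varphi=\pm1$ on $X_1$ and $\varphi=\pm i$ on $X_2$.

By Proposition \ref{prop dual}, $\nu=\sum_{x\in X}\varphi(x)\delta_x$ is a minimal extrapolation of its data, and any other one has the form $\nu+a_1+ia_2$, where $a_j$ is a real measure on $X_j$. Since $\Lambda_M$ is symmetric, both $\hat{a_1}$ and $\hat{a_2}$ vanish on $\Lambda_M$. Since $\Lambda_M$ meets every residue class modulo $2M$, we get $a_1=a_2=0$. This proves Theorem \ref{thm sharp}b.
\end{example}

To attain $2N-d-1$ exactly, we choose the frequencies so that maximizing $|\varphi|$ is a small perturbation of finding the points of a lattice that are closest to a given point. We first solve the lattice problem. In the language of \cite{DL}, we construct a suitable Delaunay polytope. For the rest of this subsection, $N\geq2d+5$, $q=N-d-1$, and $\one$ denotes a vector of ones.

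\begin{proposition}
\label{prop lattice}
There exist a real $q\times N$ matrix $B_0$ of rank $q$ with $B_0\one=0$, and a point $(c^0,y^0)\in(0,\infty)^N\times\R^q$, such that the functions
\[
Q_k(c,y)=\min\Big\{\sum_{j=1}^Nc_j\xi_j^2\colon\xi\in\R^N,\ B_0\xi=k-y\Big\},\qquad k\in\Z^q,
\]
have the following properties at $(c^0,y^0)$.
\begin{enumerate}[(a)]
\item
The set $\Delta$ of those $k$ that minimize $Q_k$ contains $0$ and has $2N-d-1$ elements.
\item
The differentials of $Q_k-Q_0$, for $k\in\Delta\setminus\{0\}$, are linearly independent.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p_0,\dots,p_{N-1}$ be the orthonormal polynomials for counting measure on $\{1,\dots,N\}$. We view them as vectors in $\R^N$, multiplied entrywise, and we put $p_N=0$. Let
\[
J=\{2,3,\dots,N-1\}\setminus\{3,5,\dots,2d+3\},
\]
so that $\#J=q-2$. The products $p_0p_l$ and $p_1p_l$, for $l\in J$, are orthogonal to $\one$, and we claim that they span $\one^\perp$. Their span contains $p_l$ for $l\in J$. By the three-term recurrence, $p_1p_l$ is a combination of $p_{l+1}$, $p_l$, and $p_{l-1}$, in which $p_{l-1}$ has a non-zero coefficient. Using this for $l=2d+4,2d+2,\dots,2$ in turn, we obtain $p_{2d+3},p_{2d+1},\dots,p_1$, which proves the claim.

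Let $O$ be the $q\times N$ matrix whose rows $o_1,\dots,o_q$ are $p_0$, $p_1$, and $p_l$ for $l\in J$. Choosing a basis among the products, we get a bipartite graph $\mathcal G$ on $\{1,\dots,q\}$, with $N-1$ edges, such that the vectors $o_io_l$, $\{i,l\}\in\mathcal G$, are linearly independent. Multiplying $O$ on the right by a rotation near the identity preserves this property and the identity $OO^t=I$. We may therefore assume that $Os=0$ for some $s\in\R^N$ with no zero entry.

Let $A'$ be the adjacency matrix of the complement of $\mathcal G$. For small $\kappa>0$, put
\[
A_\kappa=I+\kappa A',\qquad B_0=A_\kappa^{-1/2}O\diag(s),\qquad c^0_j=s_j^2,\qquad y^0=\tfrac12A_\kappa^{-1}\one.
\]
Then $B_0$ has rank $q$ and $B_0\one=0$. By least squares,
\[
Q_k(c,y)=(k-y)^tA(c)(k-y),\qquad A(c)=\big(B_0\diag(c)^{-1}B_0^t\big)^{-1},
\]
and $A(c^0)=A_\kappa$.

(a) At $(c^0,y^0)$, we have
\[
Q_k-Q_0=\sum_{i=1}^qk_i(k_i-1)+\kappa\,k^tA'k.
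\]
On $\Z^q\setminus\{0,1\}^q$, the first sum is at least a fixed positive multiple of $|k|^2$, so $Q_k>Q_0$ there if $\kappa$ is small. On $\{0,1\}^q$, we have $Q_k\geq Q_0$, with equality exactly when the support of $k$ is a clique of $\mathcal G$. As $\mathcal G$ has no triangles, its cliques are the empty set, the $q$ vertices, and the $N-1$ edges. Hence $\#\Delta=q+N=2N-d-1$.

(b) The functions $Q_k-Q_0$, $k\in\Delta\setminus\{0\}$, are related by an invertible linear map to the functions
\[
A(c)_{ii}-2(A(c)y)_i\quad(1\leq i\leq q),
\qquad
A(c)_{il}\quad(\{i,l\}\in\mathcal G).
\]
The first group has an invertible Jacobian in $y$, and the second does not depend on $y$. It remains to see that the second group has independent differentials in $c$. If $O_j$ is the $j$-th column of $O$, then
\[
\frac{\partial A}{\partial c_j}(c^0)=s_j^{-2}A_\kappa^{1/2}O_jO_j^tA_\kappa^{1/2}.
\]
As $\kappa\to0$, the gradient of $A(c)_{il}$ therefore tends to $\diag(s)^{-2}(o_io_l)$. These limits are independent, so the gradients are independent for small $\kappa$.
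\end{proof}

Next we replace $B_0$ by an integer matrix. A similar device is used in \cite{SVC}.

\begin{proposition}
\label{prop integer}
There exist integer $q\times N$ matrices $B$, with $B\one=0$ and $B\Z^N=\Z^q$, and numbers $\eta>0$, such that $(\eta B,\eta)$ is arbitrarily close to $(B_0,0)$.
\end{proposition}

\begin{proof}
The condition $B\one=0$ determines the last column, so we need only construct the first $N-1\geq q+1$ columns. Approximate those of $B_0$ by $D/a$, where $D$ is an integer matrix and $a$ is a positive integer. By integer column operations, $D=D'U$, where $U\in GL_{N-1}(\Z)$ and $D'_{ij}=0$ for $j>i$. Let $E$ have ones in the positions $(i,i+1)$ and zeros elsewhere. For each positive integer $t$, columns $2,\dots,q+1$ of $tD'+E$ form a triangular matrix with ones on the diagonal. Hence $(tD'+E)U$ maps $\Z^{N-1}$ onto $\Z^q$. With $\eta=1/(ta)$, we have $\eta(tD'+E)U\to D/a$ as $t\to\infty$.
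\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sharp}a]
\emph{Step 1: perturbing the lattice problem.} Put
\[
\Psi(\xi;c,\eta)=\sum_{j=1}^Nc_j\Big(\frac{\sin\pi\eta\xi_j}{\pi\eta}\Big)^2,
\qquad
\Psi(\xi;c,0)=\sum_{j=1}^Nc_j\xi_j^2.
\]
This is smooth in all its variables. Let $\rho=Q_0(c^0,y^0)$, and fix a closed ball $\mathcal B\subset\R^N$, centered at $0$, outside which $4\pi^{-2}\sum_jc_j^0\xi_j^2>\rho+2$.

Let $(c,y,\tilde B,\eta)$ be close to $(c^0,y^0,B_0,0)$, and consider the slices $\mathcal B_k=\{\xi\in\mathcal B\colon\tilde B\xi=k-y\}$. The Hessian of $\Psi$ in $\xi$ is positive definite on $\mathcal B$. For $k\in\Delta$, the implicit function theorem shows that $\Psi$ has a unique minimizer $\xi^{(k)}$ on $\mathcal B_k$, that it lies in the interior of $\mathcal B$, and that the minimum value is a smooth function of the parameters. We still denote this value by $Q_k$; it is close to $\rho$. Only finitely many slices can be non-empty. By compactness, on the slices with $k\notin\Delta$, the function $\Psi$ is bounded below by a fixed number larger than $\rho$.

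By Proposition \ref{prop lattice}b and the implicit function theorem, for each $(\tilde B,\eta)$ sufficiently close to $(B_0,0)$, there is $(c,y)$ close to $(c^0,y^0)$ at which the values $Q_k$, $k\in\Delta$, are all equal, and the differentials in $(c,y)$ of $Q_k-Q_0$, $k\in\Delta\setminus\{0\}$, are independent. Fix such parameters with $\tilde B=\eta B$, where $B$ and $\eta$ come from Proposition \ref{prop integer}. We take $\eta$ so small that $\eta\mathcal B\subset(-\frac12,\frac12)^N$.

\emph{Step 2: the frequencies.} The lattice $\Z^N\cap\ker B$ has rank $d+1$ and contains the primitive vector $\one$. Complete $\one$ to a basis $\one,m^{(1)},\dots,m^{(d)}$, and put
\[
m_j=(m^{(1)}_j,\dots,m^{(d)}_j)\in\Z^d,\qquad\Lambda=\{m_1,\dots,m_N\}.
\]
Then $\Lambda$ has affine dimension $d$. Since $B\Z^N=\Z^q$, the map $(t,x)\mapsto(m_j\cdot x-t)_j$ is an isomorphism from $\T\times\T^d$ onto the kernel of $B\colon\T^N\to\T^q$. Choose $\alpha\in\R^N$ with $B\alpha=y$, and define
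\[
f_{c,\alpha}=\sum_{j=1}^Nc_je^{-2\pi i\alpha_j}e_{m_j}.
\]
Each point of $\T^N$ has a unique representative $\alpha+\eta\xi$ with $\eta\xi\in[-\frac12,\frac12)^N$, and it lies in the kernel exactly when $\tilde B\xi+y\in\Z^q$. If it corresponds to $(t,x)$, then
\begin{equation}
\label{height}
\re\big(e^{-2\pi it}f_{c,\alpha}(x)\big)=\sum_jc_j\cos(2\pi\eta\xi_j)=\sum_jc_j-2\pi^2\eta^2\,\Psi(\xi;c,\eta).
\end{equation}
If $\xi\notin\mathcal B$, then $\Psi\geq4\pi^{-2}\sum_jc_j\xi_j^2>\rho+1$. By Step 1, the function \eqref{height} therefore attains its maximum exactly at the points $(t_k,x_k)$ that correspond to $\xi^{(k)}$, $k\in\Delta$. Put $\varphi=f_{c,\alpha}/\|f_{c,\alpha}\|_\infty$. Then $X=\{x_k\colon k\in\Delta\}$ and $\varphi(x_k)=e^{2\pi it_k}$. In particular, $x_k$ determines $t_k$, so the points $x_k$ are distinct.

\emph{Step 3: independence.} Keep $B$, $\eta$, and $(t_k,x_k)$ fixed, and let $(c,\alpha)$ vary near the chosen value. By \eqref{height} and the definition of $Q_k$,
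\[
\re\big(e^{-2\pi it_k}f_{c,\alpha}(x_k)\big)\leq\lambda_k(c,\alpha):=\sum_jc_j-2\pi^2\eta^2Q_k(c,B\alpha),
\]
with equality at the chosen value. Hence the two sides have the same differential there. The differentials of $\lambda_k-\lambda_0$, $k\in\Delta\setminus\{0\}$, are independent by Step 1, since $\alpha\mapsto B\alpha$ is onto. Each $\lambda_k$ is homogeneous of degree one in $c$, so its derivative in the direction $(c,0)$ is the common value $\|f_{c,\alpha}\|_\infty>0$. It follows that the differentials of all the $\lambda_k$, $k\in\Delta$, are independent. Thus the functionals $f\mapsto\re(f(x_k)\bar{\varphi(x_k)})$ on $P(\Lambda)$ are independent, and by \eqref{pairing} so are the vectors $v(x_k)$.

We conclude that $\sum_{k\in\Delta}\varphi(x_k)\delta_{x_k}$ is the only minimal extrapolation of its data, and it has $2N-d-1$ atoms. Finally, Theorem \ref{thm main}c forces $\#\Lambda\geq N$, so the frequencies $m_j$ are distinct.
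\end{proof}

\subsection{Singular continuous measures}
\label{section singular}

The first two examples prove Theorem \ref{thm sharp}c,d.

\begin{example}
Given $\Lambda$ and $\theta$, choose distinct $m,n\in\Lambda$ with $\theta\cdot(m-n)=w_\Lambda(\theta)$. The set $Z=\{x\colon(m-n)\cdot x\in\Z\}$ has $\HH^{d-1}(Z)=|m-n|$ and normal $(m-n)/|m-n|$. Let $F$ be the data of $e_n\HH^{d-1}|_Z$. This measure is minimal by Proposition \ref{prop dual}d, and $F(m)=F(n)=\epsilon$. Theorem \ref{thm BL}b gives $S=Z$, and so equality holds in \eqref{width}.
\end{example}

\begin{example}
Let $d\geq2$, and define $\varphi\in P(\Lambda_M)$ by
\[
\varphi(x)=\cos(2\pi Mx_1)+i\,\psi(x)\sin(2\pi Mx_1),
\qquad
\psi(x)=1-2\prod_{j=2}^d\sin^2(\pi Mx_j).
\]
Then $1-|\varphi|^2=(1-\psi^2)\sin^2(2\pi Mx_1)\geq0$. Let $\sigma$ be a positive measure with support $X$, and let $F$ be the data of $\varphi\sigma$, so that $S=X$. This set contains the $2M$ hyperplanes on which $2Mx_1\in\Z$ and, for each $j\geq2$, the $M$ hyperplanes on which $Mx_j\in\Z$. Hence $\HH^{d-1}(S)\geq(d+1)M$. If $d=2$, then $\psi=\cos(2\pi Mx_2)$, and $S$ is a grid of $4M$ circles of length one.

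If $n\in\Gamma$, then $\varphi=\varphi_n$ on $S$ by Proposition \ref{prop dual}b,c. However, $\varphi=e^{2\pi iMx_1}$ on the circle $x_2=\dots=x_d=0$, while $\varphi=e^{-2\pi iMx_1}$ on the circle $x_2=\dots=x_d=1/(2M)$. Hence $\Gamma=\emptyset$.
\end{example}

When $d=2$, the function $1-|\varphi|^2$ in this example is the square of a real trigonometric polynomial $g$, so that $(\varphi,g)$ maps the torus into the unit sphere of $\C\times\R=\R^3$. To prove Theorem \ref{thm open}, we construct, in every dimension, a map of this kind that has enough deformations to follow any small change in the data. We use the rotations
\[
R(t)(\zeta,\gamma)=(e^{2\pi it}\zeta,\gamma),
\qquad
\Pi(\zeta,\gamma)=(\gamma+i\re\zeta,\ \im\zeta),
\]
and the skew maps $\Omega_a(\zeta,\gamma)=(a\gamma,-\re(\bar a\zeta))$, where $a\in\C$. Put $z_j=e^{2\pi ix_j}$. Define maps $u_j=(\psi_j,\gamma_j)$ from $\T^j$ to the unit sphere by $u_0=(3/5,4/5)$ and $u_j=\Pi R(Mx_j)u_{j-1}$. That is,
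\begin{equation}
\label{recursion}
\psi_j=\gamma_{j-1}+i\re(z_j^M\psi_{j-1}),
\qquad
\gamma_j=\im(z_j^M\psi_{j-1}).
\end{equation}
We embed them in the smooth family
\[
u_j^s=\Pi\,\big[\exp(\Omega_{s_{j,M}})R(x_j)\big]\cdots\big[\exp(\Omega_{s_{j,1}})R(x_j)\big]\,u^s_{j-1}.
\]
Here the parameter $s$ consists of the numbers $s_{j,l}\in\C$, together with local coordinates, centered at $u_0$, for a point $u_0^s$ of the sphere. Each $u_j^s$ takes values in the sphere and has \emph{degree at most $M$}, by which we mean that its frequencies lie in $\{-M,\dots,M\}^j$. Divisibility below refers to the ring of trigonometric polynomials, which has unique factorization.

\begin{proposition}
\label{prop sphere}
\leavevmode
\begin{enumerate}[(a)]
\item
If $h$ is a trigonometric polynomial on $\T^j$ and $h\gamma_j$ has degree at most $M+M'$, where $M'\geq0$, then $h$ has degree at most $M'$.
\item
A trigonometric polynomial that vanishes on $Z=\{x\in\T^d\colon\gamma_d=0,\ \psi_{d-1}\neq0\}$ is divisible by $\gamma_d$.
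\item
If $\omega\colon\T^j\to\R^3$ has degree at most $M$ and $\omega\cdot u_j\equiv0$, then $\omega$ is a directional derivative of $s\mapsto u_j^s$ at $s=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By induction from \eqref{recursion}, $\psi_j$ and $\gamma_j$ are non-zero, and in each of them every variable $z_1,\dots,z_j$ occurs with exponent $M$ or $-M$. Since $\gamma_j$ is real, both exponents occur in it. The highest exponents of a variable add under multiplication, and so do the lowest.

(b) We first show that $\psi_j$ and $\bar{\psi_j}$ are coprime. This is clear for $j=0$. For $j\geq1$, a common divisor divides $\gamma_{j-1}$ and $\re(z_j^M\psi_{j-1})$. The first fact shows that, up to a unit, it does not involve $z_j$. The second then shows that it divides $\psi_{j-1}$ and $\bar{\psi_{j-1}}$, so it is a unit by induction.

Consequently,
\[
2iz_d^M\gamma_d=\psi_{d-1}z_d^{2M}-\bar{\psi_{d-1}}
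\]
is a primitive polynomial in $z_d$. It has $2M$ distinct roots on the unit circle at each point of $\T^{d-1}$ where $\psi_{d-1}\neq0$. Let $h$ vanish on $Z$. Multiply $h$ by a power of $z_d$, and divide it by this polynomial over the field of rational functions in $z_1,\dots,z_{d-1}$. The remainder has degree less than $2M$ in $z_d$ and has $2M$ roots at each such point, so it is zero. Gauss's lemma completes the proof.

(c) The case $j=0$ is clear. Let $j\geq1$, and abbreviate $z=z_j$, $\psi=\psi_{j-1}$, and $\gamma=\gamma_{j-1}$. Write $\omega=\Pi(f,b)$, with $f=\sum_{|l|\leq M}f_lz^l$ and $b=\sum_{|l|\leq M}b_lz^l$, where $b_{-l}=\bar{b_l}$. The hypothesis is
\[
\re(fz^{-M}\bar\psi)+b\gamma=0.
\]
We compare the coefficients of $z^{-l}$. For $M<l\leq2M$, we get $f_{M-l}=0$. For $l=0$, we get $(f_M,b_0)\cdot u_{j-1}=0$. For $1\leq l\leq M$, we get $f_{M-l}\bar\psi+2b_{-l}\gamma=0$. In the last case, put $a_l=f_{M-l}\gamma-2b_{-l}\psi$. The identity $|\psi|^2+\gamma^2=1$ gives
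\[
f_{M-l}=a_l\gamma,\qquad b_{-l}=-a_l\bar\psi/2,
\]
and $a_l$ is a constant by (a). Therefore,
\begin{align*}
(f,b)&=(z^Mf_M,b_0)+\sum_{l=1}^M\big(a_lz^{M-l}\gamma,\ -\re(\bar{a_l}z^l\psi)\big)\\
&=R(x_j)^M(f_M,b_0)+\sum_{l=1}^MR(x_j)^{M-l}\,\Omega_{a_l}R(x_j)^l\,u_{j-1}.
\end{align*}
By induction, $(f_M,b_0)$ is a directional derivative of $u_{j-1}^s$. After applying $\Pi$, the $l$-th term of the sum is the derivative of $u_j^s$ with respect to $s_{j,l}$ in the direction $a_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm open}]
Write $u_d^s=(\varphi_s,g_s)$, and omit $s$ when it is $0$. We have $\varphi_s\in P(\Lambda_M)$ and $|\varphi_s|^2=1-g_s^2$. Let $X_s=\{g_s=0\}$ and $v_s$ be the objects attached to $\varphi_s$ in Section \ref{section prelim}.

By finite dimensionality, there are distinct points $y_1,\dots,y_K\in Z$ such that every trigonometric polynomial of degree at most $2M$ that vanishes at them vanishes on $Z$. By Proposition \ref{prop sphere}b, such a polynomial is divisible by $g=\gamma_d$. Since $\partial g/\partial x_d\neq0$ on $Z$, there are smooth functions $y_k(s)\in X_s$, defined for small $s$, with $y_k(0)=y_k$. For $c\in(0,\infty)^K$, put
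\[
\nu_{s,c}=\sum_{k=1}^Kc_k\,\varphi_s(y_k(s))\,\delta_{y_k(s)},
\qquad
\Theta(s,c)=\sum_{k=1}^Kc_k\,v_s(y_k(s)).
\]
By Proposition \ref{prop dual}d, $\nu_{s,c}$ is a minimal extrapolation of $\Theta(s,c)$, with certificate $\varphi_s$ and $\epsilon=\sum_kc_k$. Let $\mathcal A_s$ be the real vector space of all $f\in P(\Lambda_M)$ such that $\re(f\bar{\varphi_s})$ vanishes at every $y_k(s)$.

\emph{Step 1: elements of $\mathcal A_0$ are derivatives.} If $f\in\mathcal A_0$, then $\re(f\bar\varphi)=-bg$ for a real trigonometric polynomial $b$, which has degree at most $M$ by Proposition \ref{prop sphere}a. By Proposition \ref{prop sphere}c, there is a direction in $s$ for which the derivatives at $0$ are $(\dot\varphi,\dot g)=(f,b)$.

\emph{Step 2: $\Theta$ is a submersion at $(0,\one)$.} Suppose that $\re\<f,\cdot\>$ annihilates the range of the differential. The derivatives in $c$ show that $f\in\mathcal A_0$. We now differentiate in the direction given by Step 1. From $g_s(y_k(s))=0$, we get $\dot y_k\cdot\nabla g(y_k)=-b(y_k)$. Hence, by \eqref{pairing},
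\[
0=\re\<f,\dot\Theta\>
=\sum_k\Big(\re(f\bar{\dot\varphi})+\dot y_k\cdot\nabla(-bg)\Big)(y_k)
=\sum_k\big(|f(y_k)|^2+b(y_k)^2\big).
\]
So $f$ and $b$ vanish at every $y_k$. By Proposition \ref{prop sphere}a,b, we have $(f,b)=g\,\omega$ for a constant vector $\omega\in\R^3$, and then $\omega\cdot u_d\equiv0$. The components of $u_d$ are $\gamma_{d-1}$, $\re(z_d^M\psi_{d-1})$, and $\im(z_d^M\psi_{d-1})$, which are linearly independent. Thus $\omega=0$ and $f=0$.

It follows that $\Theta$ maps every neighborhood of $(0,\one)$ onto a set with non-empty interior. It remains to verify the conclusions of the theorem for $F=\Theta(s,c)$, when $(s,c)$ is close to $(0,\one)$.

\emph{Step 3: $S=X_s$.} Let $\mathcal D_s$ be the range of the differential of $s\mapsto\varphi_s$ at $s$, and let $\mathcal A_s'$ consist of all $f\in P(\Lambda_M)$ with $\re(f\bar{\varphi_s})=0$ on $X_s$. Differentiating $|\varphi_s|^2+g_s^2=1$ gives $\mathcal D_s\subset\mathcal A_s'\subset\mathcal A_s$, and Step 1 gives $\mathcal D_0=\mathcal A_0$. Since rank is lower semicontinuous, for small $s$ we have
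\[
\dim\mathcal A_s\leq\dim\mathcal A_0=\dim\mathcal D_0\leq\dim\mathcal D_s.
\]
Therefore $\mathcal A_s'=\mathcal A_s$. By \eqref{pairing}, the vectors $v_s(y_k(s))$ have the same span as $v_s(X_s)$. Proposition \ref{prop S}a now gives $S=X_s$.

\emph{Step 4: $\Gamma=\emptyset$.} The inequalities $|F(n)|<\sum_kc_k$ are open conditions, so it suffices to prove them at $(0,\one)$. If one of them fails, then $\varphi\bar{e_n}$ takes a common value $\lambda$ at all the $y_k$. By Proposition \ref{prop sphere}a,b, we get $\varphi-ag=\lambda e_n$ for a constant $a$. However,
\[
\varphi-ag=\gamma_{d-1}+\tfrac i2(1+a)\psi_{d-1}z_d^M+\tfrac i2(1-a)\bar{\psi_{d-1}}z_d^{-M}
\]
contains at least two different powers of $z_d$, which is a contradiction.

\emph{Step 5: the surface measure.} Theorem \ref{thm main}b gives $\HH^{d-1}(S)\leq2dM$. Choose a compact subset of $\{\psi_{d-1}\neq0\}\subset\T^{d-1}$ of measure at least $1/2$. Above each of its points, $g$ has $2M$ simple zeros in $x_d$, and they persist, uniformly, for small $s$. Projecting to $\T^{d-1}$ gives $\HH^{d-1}(S)\geq M$. Finally, $S$ is a smooth hypersurface near each $y_k(s)$, so the support of the finite measure $\tau=\HH^{d-1}|_S$ contains that of $\nu_{s,c}$. By Step 3, Proposition \ref{prop S}b applies with $\nu_0=\nu_{s,c}$. It gives a minimal extrapolation $h\varphi_s\tau$ with $h>0$, which is singular and, since $d\geq2$, has no atoms.
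\end{proof}

\end{document}
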